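\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Chaotic Size Dependence and Incongruent Ground States\\ in the Long-Range Ising Spin Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the one-dimensional Ising spin glass with coupling variances $|i-j|^{-\rho}$ has a continuum of mutually incongruent ground states for every $1<\rho<2$, with or without a Gaussian external field. At zero and at low temperature, every periodic metastate is non-atomic, and the finite volume states almost surely fail to converge along any given sequence of volumes. We deduce this from an estimate on disorder chaos with a sharp threshold: a perturbation of relative variance $t$ changes a positive fraction of the ground state of $N$ spins as soon as $tN\to\infty$. The proofs take as input two recent results on the overlap within a single finite sample.
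\end{abstract}

\section{Introduction}

Let $N\geq4$ and arrange the sites of $\Lambda_N=\{-\lceil N/2\rceil+1,\dots,\lfloor N/2\rfloor\}$ on a ring, with distance $d_N(i,j)=\min(|i-j|,N-|i-j|)$. For $\sigma\in\{-1,1\}^{\Lambda_N}$, we set
\begin{equation}\label{eq:HN}
H_N(\sigma)=\sum_{i<j}\frac{g_{ij}}{d_N(i,j)^{\rho/2}}\,\sigma_i\sigma_j+h\sum_i z_i\sigma_i .
\end{equation}
The disorder $\omega=(g,z)$ consists of independent standard Gaussians $g_{ij}=g_{ji}$ and $z_i$ indexed by all of $\mathbb Z$, so that one realization of $\omega$ serves for every $N$. The exponent $1<\rho<2$ and the field strength $h\geq0$ are fixed throughout. At temperature $T=1/\beta>0$, the Gibbs measure $\Gamma_N=\Gamma_{N,\omega}$ is proportional to $e^{\beta H_N}$. At $T=0$, it is uniform on the maximizers of $H_N$. The maximizer $\sigma^*$ is almost surely unique, up to a global sign if $h=0$.

The model \eqref{eq:HN} was introduced by Kotliar, Anderson and Stein \cite{KAS}, who predicted a spin glass phase in this range of $\rho$. It is a standard testing ground for the competing theories of spin glasses with a spatial structure. In the droplet theory of Fisher and Huse \cite{FH}, a single ground state (or a single pair, if $h=0$) is selected as $N\to\infty$, and reversing a positive fraction of its spins costs an energy that grows like a power of $N$. In the picture suggested by replica symmetry breaking, there are uncountably many states, and the one that is seen near the origin keeps changing with $N$. Newman and Stein \cite{NS} called the latter phenomenon chaotic size dependence. We refer to \cite{NRS,Read14} for a full account of these scenarios.

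The object that distinguishes them is the metastate of Aizenman and Wehr \cite{AW}. Setting the spins outside $\Lambda_N$ equal to $1$, we regard $\Gamma_N$ as a point of the compact space $\mathcal P$ of probability measures on $\{-1,1\}^{\mathbb Z}$. The law of $(\omega,\Gamma_{N,\omega})$ then converges along subsequences. For any such limit, the conditional law $\kappa_\omega$ of the second coordinate given $\omega$ is called a \emph{(periodic) metastate}. It is \emph{trivial} if it is almost surely a point mass.

We compare two configurations through their overlap and their density of broken bonds,
\[
q_N(\sigma,\sigma')=\frac1N\sum_{i\in\Lambda_N}\sigma_i\sigma_i',\qquad
\ell_N(\sigma,\sigma')=\frac1N\sum_{i\in\Lambda_N}\one\{\sigma_i\sigma_{i+1}\neq\sigma_i'\sigma_{i+1}'\},
\]
where $i+1$ is understood on the ring. For configurations on $\mathbb Z$, we write $q$ and $\ell$ for the limits of the corresponding averages over $\{-n,\dots,n\}$. Two configurations are \emph{incongruent} if $\ell>0$.

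Rigorous information on the metastate of \eqref{eq:HN} has been limited to rapidly decaying couplings, where Read \cite{Read17} proved that the ground state metastate is trivial for $\rho>3$. For $1<\rho<2$, the question has been studied numerically, see \cite{JRY} and the references there. In this range the couplings are not absolutely summable, and Gandolfi, Newman and Stein \cite{GNS} found exotic states with infinite local fields. Such states do not occur in a metastate, so they do not decide the question.

There has been much recent progress on two replicas of a single finite sample. Franz \cite{Franz} proved spin glass order at low temperature, and showed that the overlap in a large window follows the global overlap. Order in zero field was obtained independently by Okuyama and Ohzeki, as described in \cite{Franz}. Franz, Parisi and Ricci-Tersenghi \cite{FPR} then proved that $q_N^2$ does not concentrate at low positive temperature, for all $1<\rho<2$. Their theorem detects an event whose probability is of order $T$. It does not compare different volumes or different realizations of the distant couplings.

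In this paper we make these comparisons, and we find that the many-state picture is the correct one. Constants may depend on $\rho$ and $h$, but on nothing else unless indicated.

\begin{theorem}\label{thm:main}
There exist $T_0,\delta>0$ with the following property. Let $0\leq T\leq T_0$ and let $\kappa$ be any periodic metastate at temperature $T$. Then, for almost every $\omega$ and $\kappa_\omega\otimes\kappa_\omega$-almost every $(\Gamma,\Gamma')$,
\begin{equation}\label{eq:apart}
\Gamma\otimes\Gamma'\big(|q|\leq1-\delta\ \text{ and }\ \ell>0\big)=1,
\end{equation}
whereas
\begin{equation}\label{eq:together}
\Gamma\otimes\Gamma\big(|q|>1-\delta\big)>0 .
\end{equation}
In particular, $\kappa_\omega$ has no atoms for almost every $\omega$.
\end{theorem}

To state the consequence for ground states, let $J_{ij}=|i-j|^{-\rho/2}g_{ij}$. We call $\sigma\in\{-1,1\}^{\mathbb Z}$ a \emph{ground state} if $\sum_{0<|j-i|\leq R}J_{ij}\sigma_j$ has a finite limit as $R\to\infty$ for every $i$, and if
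\begin{equation}\label{eq:GS}
\sum_{i\in A}\sigma_i\Big(hz_i+\sum_{j\notin A}J_{ij}\sigma_j\Big)\geq0\qquad\text{for every finite }A\subset\mathbb Z .
\end{equation}
The convergence requirement excludes infinite local fields.

\begin{cor}\label{cor:main}
Let $0\leq T\leq T_0$ and let $N_k\to\infty$ be any deterministic sequence. For almost every $\omega$, the limit points of $(\Gamma_{N_k,\omega})_k$ contain a Cantor set in which any two distinct elements satisfy \eqref{eq:apart}. At $T=0$, this set can be chosen to consist of measures $\delta_\sigma$ (if $h>0$) or $\frac12(\delta_\sigma+\delta_{-\sigma})$ (if $h=0$), where $\sigma$ is a ground state.
\end{cor}

Thus there are continuum many ground states, any two of which disagree on a positive density of bonds, and all of them are limits of finite volume maximizers. Two statements about finite systems lie behind this. The first says that space-filling excitations cost a bounded energy. Let
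\[
D_N=H_N(\sigma^*)-\max\{H_N(\sigma):\ \ell_N(\sigma,\sigma^*)\geq\delta\},
\]
and let $\sigma^\pm$ maximize $H_N$ subject to $\sigma_0\sigma_1=\pm1$.

\begin{prop}\label{prop:excitations}
There exist $\lambda,c,N_0>0$ such that, for all $N\geq N_0$ and $E\geq0$,
\begin{equation}\label{eq:excitations}
\PP(D_N>E)\leq e^{-\lambda E},\qquad \PP\big(\ell_N(\sigma^+,\sigma^-)\geq\delta\big)\geq c .
\end{equation}
\end{prop}

The second bound means that, with probability bounded away from zero, changing a single coupling can rearrange a positive fraction of the system. Next we perturb all couplings slightly. For $0<t\leq1$ and an independent copy $\tilde g$ of $g$, let
\[
g^t=(1-t)g+\sqrt{2t-t^2}\,\tilde g,\qquad \omega^t=(g^t,z),
\]
and let $\langle\cdot\rangle_t$ denote the expectation under $\Gamma_{N,\omega}\otimes\Gamma_{N,\omega^t}$.

\begin{prop}\label{prop:chaos}
Let $N\geq N_0$ and $\tau=tN$. If $0\leq T\leq T_0$ and $\tau\geq2$, then
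\begin{equation}\label{eq:chaos}
\E\big\langle\one\{\ell_N\leq\delta\}\big\rangle_t\leq C\,\frac{\log\tau}{\sqrt\tau}.
\end{equation}
If $T=0$, then for all $\tau>0$
\begin{equation}\label{eq:stable}
\E\big\langle1-q_N^2\big\rangle_t\leq C\tau^{1/4}.
\end{equation}
\end{prop}

Each broken bond has exactly one endpoint at which $\sigma_i\sigma_i'$ takes its less frequent value. Hence
\begin{equation}\label{eq:lq}
\ell_N\leq1-|q_N| ,
\end{equation}
and Proposition \ref{prop:chaos} locates the onset of chaos at $t\asymp1/N$ for both $q_N$ and $\ell_N$. For comparison, the droplet theory assigns the energy $N^{1-\rho/2}$ to macroscopic excitations \cite{FH}. It therefore predicts stability as long as $tN\ll N^{2-\rho}$.

\begin{remark}
We do not determine the overlap of two independent samples from the metastate. At $h=0$, the analogy with mean field theory suggests that it vanishes, while we only prove $|q|\leq1-\delta$. The proofs use Gaussian disorder and periodic boundary conditions, and they give no information on nearest neighbor models.
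\end{remark}

Let us outline the argument. An inequality that follows from Pr\'ekopa's theorem upgrades the rare event found in \cite{FPR} to the exponential tail in \eqref{eq:excitations}. If the perturbed ground state stayed close to the original one, its low-lying excitations would produce a near tie along a direction that is independent of the perturbation. This is unlikely, which gives \eqref{eq:chaos}. To pass to the metastate, we must know that the change is visible in a fixed window as $N\to\infty$. For this we merge the two samples into one Gaussian system with an additional spin, which selects the sample, and we run the window comparison of \cite{Franz} in the enlarged system. A link between disorder chaos and incongruent states was explored for short-range models by Arguin, Newman and Stein \cite{ANS}.

Section \ref{sec:notation} fixes the notation and states the two results that we take from \cite{Franz,FPR}. Section \ref{sec:local} compares local and global overlaps. Propositions \ref{prop:excitations} and \ref{prop:chaos} are proved in Sections \ref{sec:exc} and \ref{sec:chaos}, and Theorem \ref{thm:main} and Corollary \ref{cor:main} in Section \ref{sec:meta}.

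\section{Notation and Preliminaries}\label{sec:notation}

We put $\theta=1-\rho/2>0$. For a pair $e=\{i,j\}\subset\Lambda_N$, we write $\sigma_e=\sigma_i\sigma_j$ and $v_e=d_N(i,j)^{-\rho}$, so that $N\leq\sum_ev_e\leq\zeta(\rho)N$. Brackets $\langle\cdot\rangle$ denote the average over independent samples from $\Gamma_N$. At fixed $N$, the measure $\Gamma_N$ converges almost surely to its zero temperature version as $\beta\to\infty$. Bounds that are uniform in $\beta$ therefore extend to $T=0$.

For $1\leq j\leq N$, a \emph{window} of length $j$ is one of the $N$ rotations of an arc of $j$ sites. Given two configurations, let $q_B=|B|^{-1}\sum_{i\in B}\sigma_i\sigma_i'$ and $Q_j=N^{-1}\sum_Bq_B^2$, where the sum runs over these $N$ windows. Then $Q_1=1$, $Q_N=q_N^2$ and
\begin{equation}\label{eq:Qj}
Q_j-q_N^2=\frac1N\sum_B(q_B-q_N)^2\in[0,1].
\end{equation}
Let $w_j(e)$ be $j^{-2}$ times the number of windows of length $j$ that contain $e$. Expanding the squares gives
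\begin{equation}\label{eq:wj}
\sum_ew_j(e)(1-\sigma_e\sigma_e')=\frac N2(1-Q_j).
\end{equation}
Since $w_j(e)\leq1/j$, and $w_j(e)=0$ for pairs at distance $j$ or more, we also have
\begin{equation}\label{eq:wv}
j^{1-\rho}w_j(e)\leq v_e .
\end{equation}
For a family $u=(u_e)$ of nonnegative numbers, we define the pressure
\[
p(u)=\frac1N\,\E\log\sum_\sigma\exp\Big(\sum_e\sqrt{u_e}\,g_e\sigma_e+\beta h\sum_iz_i\sigma_i\Big).
\]

We rely on the following two theorems. Both hold with or without the field.

\begin{theorem}[{\cite[Theorem 1]{FPR}}]\label{thm:FPR}
There exist $a,K,T_1,N_1>0$ such that, for $0<T\leq T_1$ and $N\geq N_1$,
\[
aT\leq\E\langle q_N^4\rangle-\big(\E\langle q_N^2\rangle\big)^2\leq1-\E\langle q_N^2\rangle\leq KT .
\]
\end{theorem}

\begin{theorem}[{\cite[Lemma 4]{Franz}}]\label{thm:Franz}
If $u\geq0$ is invariant under the rotations of the ring, then for all $\mu>0$ and $1\leq j\leq N$
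\[
0\leq p(u+\mu w_N)-p(u+\mu w_j)\leq4096\sqrt{\mu/j}.
\]
\end{theorem}

We also need the concavity of the pressure in the variances. This is a theorem of Pei, which is reproduced in \cite[Lemma 6]{Franz}; see also \cite[Section 4]{ALMP}. We recall the short proof because we apply it to a system with three-spin terms.

\begin{lemma}\label{lm:concave}
Let $\chi_1,\dots,\chi_m$ be products of Ising spins on a finite set, and let $g_1,\dots,g_m$ be independent standard Gaussians. Then
\[
\Phi(u)=\E\log\sum_\sigma\exp\Big(\sum_a\sqrt{u_a}\,g_a\chi_a(\sigma)\Big)
\]
is concave on $[0,\infty)^m$, and $\partial_a\Phi=\frac12\E(1-\langle\chi_a\rangle^2)$ if $u_a>0$.
\end{lemma}

\begin{proof}
The derivative follows from Gaussian integration by parts. By continuity, it is enough to prove concavity on the open orthant. Put $F(b)=\Phi(b_1^2,\dots,b_m^2)$. For $x\in\mathbb R^m$, we have
\[
x\cdot\nabla^2F\,x=\tfrac12\E\langle X^2\rangle,\qquad X=\sum_ax_ag_a\big(\chi_a(\sigma)-\chi_a(\sigma')\big),
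\]
where $\sigma,\sigma'$ are two replicas. Conditionally on $(\sigma,\sigma')$, the vector $g$ has a log-concave density with respect to the standard Gaussian measure, because the logarithm of the partition function is convex in $g$. Its law is invariant under $g_a\mapsto\chi_a(\sigma\sigma')g_a$, and this map changes the sign of $X$. So $X$ has conditional mean zero, and the Brascamp--Lieb inequality \cite{BL} gives
\[
x\cdot\nabla^2F\,x\leq\frac12\sum_ax_a^2\,\E\big\langle(\chi_a(\sigma)-\chi_a(\sigma'))^2\big\rangle=2\sum_ax_a^2\,\partial_a\Phi .
\]
The chain rule gives $\partial_a\partial_{a'}F=2\delta_{aa'}\partial_a\Phi+4b_ab_{a'}\partial_a\partial_{a'}\Phi$, so that $\nabla^2\Phi\leq0$.
\end{proof}

Finally, we record an identity that we use twice. Suppose that a spin product $\chi$ enters a Hamiltonian through the term $\xi\chi$. Let $Z_\pm$ be the partition functions restricted to $\chi=\pm1$, with this term omitted, and let $\Gamma^\pm$ be the Gibbs measures conditioned on $\chi=\pm1$. Neither depends on $\xi$. For any symmetric function $F$ of two replicas,
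\begin{equation}\label{eq:sech}
\beta\big\langle\one\{\chi(\sigma)\neq\chi(\sigma')\}F\big\rangle=k_T(\xi+\Delta)\;\Gamma^+\otimes\Gamma^-(F),
\qquad \Delta=\frac T2\log\frac{Z_+}{Z_-}.
\end{equation}
Here $k_T(x)=\frac\beta2\sech^2(\beta x)$ is a centered probability density with variance $\pi^2T^2/12\leq T^2$.

\section{Bounds on Local Overlaps}\label{sec:local}

We first place two correlated samples in one Gibbs measure. Fix $0\leq t\leq1$ and let $\tau=tN$. Given independent copies $g^0,g^1$ of $g$, let $H^\pm$ be the Hamiltonian \eqref{eq:HN} with the fields $z$ and the couplings
\[
g^\pm=\sqrt{1-t/2}\;g^0\pm\sqrt{t/2}\;g^1 .
\]
The pair $(g^+,g^-)$ has the same law as $(g,g^t)$. Set $V=\frac t2\sum_ev_e$, so that $\tau/2\leq V\leq C\tau$, and let $\xi\sim\mathcal N(0,2V)$ be independent of everything else. With an additional spin $s=\pm1$, we define
\[
\widehat H(\sigma,s)=H^s(\sigma)+\xi s ,
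\]
and we write $\langle\cdot\rangle^\wedge$ for the corresponding Gibbs average. This is a model of the type considered in Lemma \ref{lm:concave}, with the spin products $\sigma_e$, $s\sigma_e$, $\sigma_i$ and $s$. For $t=0$, the spin $s$ decouples and we recover $\Gamma_N$.

Let $Z_\pm$ be the partition functions of $H^\pm$, and let $\Delta$ be as in \eqref{eq:sech}. As a function of $g^1$, the quantity $\Delta$ is odd and $\sqrt V$-Lipschitz. For $t>0$, Gaussian concentration therefore gives $\E e^{y\Delta}\leq e^{y^2V/2}$ for all real $y$, and hence
\begin{equation}\label{eq:Delta}
\E\Delta^2\leq V,\qquad \E e^{\Delta^2/(4V)}\leq\sqrt2 .
\end{equation}
The second bound follows by taking $y$ to be an independent Gaussian of variance $1/(2V)$.

The next lemma adapts the doubling argument of \cite[Section 2.1]{Franz} to $\widehat H$. The point is that the additional spin changes the total free energy only by $O(1+\sqrt\tau)$.

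\begin{lemma}\label{lm:extended}
For $0<T\leq1$, $0\leq t\leq1$ and $1\leq j\leq N$, we have
\[
\beta\,\E\big\langle Q_j-q_N^2\big\rangle^\wedge\leq C\big(j^{-\theta}+\sqrt\tau\,j^{-2\theta}\big).
\]
In particular, for $t=0$,
\begin{equation}\label{eq:lock}
\E\big\langle Q_j-q_N^2\big\rangle\leq CTj^{-\theta}.
\end{equation}
\end{lemma}

\begin{proof}
The coefficient of $\sigma_e$ in $\beta\widehat H$ has variance $u_e^0=\beta^2(1-t/2)v_e$. Let $\widehat p(u)$ be $N^{-1}$ times the expected logarithm of the partition function when $u^0$ is replaced by $u\geq0$ and all other terms are left unchanged. The partition function equals $2\sqrt{Z_+Z_-}\cosh\beta(\xi+\Delta)$, and the bound $\E\Delta^2\leq V$ holds for every $u$. It follows that
\begin{equation}\label{eq:phat}
0\leq\widehat p(u)-p\big(u+\beta^2tv/2\big)\leq\varepsilon:=\frac{1+2\beta\sqrt V}{N}.
\end{equation}

Now let $j<N$, $k=\min(2j,N)$ and $\mu=\beta^2k^{1-\rho}/2$. By \eqref{eq:wv}, we have $\mu w_k\leq u^0$. Lemma \ref{lm:concave} bounds $\widehat p$ by its tangent at $u^0$. Together with \eqref{eq:wj}, this gives
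\[
\frac\mu4\,\E\langle Q_j-Q_k\rangle^\wedge\leq\widehat p(u^0)-\widehat p(u^0-\mu w_k+\mu w_j).
\]
The family $u=\beta^2v-\mu w_k$ is nonnegative and rotation invariant. By \eqref{eq:phat} and the two inequalities of Theorem \ref{thm:Franz}, the right hand side is at most
\[
p(u+\mu w_k)-p(u+\mu w_j)+\varepsilon\leq p(u+\mu w_N)-p(u+\mu w_j)+\varepsilon\leq4096\sqrt{\mu/j}+\varepsilon .
\]
Since $k\leq2j$ and $T\leq1$, we obtain
\[
\beta\,\E\langle Q_j-Q_k\rangle^\wedge\leq Cj^{-\theta}+C(1+\sqrt\tau)\,\frac{j^{\rho-1}}N .
\]
We sum this inequality over those lengths $j,2j,4j,\dots$ that are smaller than $N$. The left hand side telescopes, and the right hand side sums to at most $Cj^{-\theta}+C(1+\sqrt\tau)N^{-2\theta}$. The claim follows because $N\geq j$.
\end{proof}

Replicas with opposite values of $s$ are samples from the two different systems. This allows us to compare the local and the global overlap across the perturbation.

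\begin{lemma}\label{lm:cross}
Let $0\leq T\leq1$, $0<t\leq1$ and $\tau=tN\geq T^2$. For every window $B$ of length $j$,
\[
\E\big\langle(q_B-q_N)^2\big\rangle_t\leq C\tau^{1/4}j^{-\theta/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $T>0$. Let $\Gamma^\pm$ be the Gibbs measures of $H^\pm$, and put $X=\Gamma^+\otimes\Gamma^-(Q_j-q_N^2)\in[0,1]$. By \eqref{eq:Qj} and rotation invariance, the quantity to be bounded is $\E X$. Since $Q_j-q_N^2\geq0$, identity \eqref{eq:sech} with $\chi=s$ gives
\[
\beta\,\E\big\langle Q_j-q_N^2\big\rangle^\wedge\geq\E\big[X\,k_T(\xi+\Delta)\big].
\]
Both $X$ and $\Delta$ are independent of $\xi$. Jensen's inequality for the density $k_T$ shows that
\[
\E_\xi\,k_T(\xi+\Delta)=\int k_T(x)\,\frac{e^{-(x-\Delta)^2/(4V)}}{\sqrt{4\pi V}}\,dx
\geq\frac{e^{-(\Delta^2+T^2)/(4V)}}{\sqrt{4\pi V}}
\geq\frac c{\sqrt\tau}\,e^{-\Delta^2/(4V)},
\]
where we used $T^2/2\leq V\leq C\tau$. Put $y=\sqrt\tau\,j^{-\theta}$. By Cauchy--Schwarz, \eqref{eq:Delta} and Lemma \ref{lm:extended},
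\[
(\E X)^2\leq\E\big[Xe^{-\Delta^2/(4V)}\big]\,\E e^{\Delta^2/(4V)}\leq C(y+y^2).
\]
As $\E X\leq1$, this implies $\E X\leq C\sqrt y$.
\end{proof}

We close this section by translating Theorem \ref{thm:FPR} into a statement about broken bonds. This fixes the constants $\delta,\lambda,T_0,N_0$ for the rest of the paper.

\begin{lemma}\label{lm:bonds}
There exist $0<\delta\leq1/12$, $\lambda>0$, $0<T_0\leq\min(1,T_1,\delta/(4K))$ and $N_0\geq N_1$ such that
\[
\E\big\langle\one\{\ell_N\geq3\delta\}\big\rangle\geq\lambda T\qquad\text{for }0<T\leq T_0,\ N\geq N_0 .
\]
\end{lemma}

\begin{proof}
Let $Y=1-q_N^2$ and $\delta_1=a/(2K)\leq1/2$. Theorem \ref{thm:FPR} gives $\E\langle Y^2\rangle\geq aT$ and $\E\langle Y\rangle\leq KT$. Since $Y^2\leq\delta_1Y+\one\{Y>\delta_1\}$, the event $Y>\delta_1$ has probability at least $aT/2$ under $\E\langle\cdot\rangle$. By \eqref{eq:lock} and Markov's inequality, we can fix $j$, independently of $T$ and of $N>j$, so that the event $Q_j-q_N^2>\delta_1/2$ has probability at most $aT/4$. Hence $1-Q_j\geq\delta_1/2$ with probability at least $aT/4$.

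A window without a broken bond has $q_B^2=1$, and each bond lies in fewer than $j$ windows. Therefore $1-Q_j\leq j\ell_N$. The lemma follows with $3\delta=\delta_1/(2j)$ and $\lambda=a/4$.
\end{proof}

\section{Proof of the Excitation Bounds}\label{sec:exc}

Lemma \ref{lm:bonds} concerns an event of probability of order $T$. The following inequality turns it into a statement about typical samples. Products of configurations are taken site by site.

\begin{lemma}\label{lm:prekopa}
Let $T>0$ and $\mathcal E\subset\{-1,1\}^{\Lambda_N}$. Put $W(\sigma)=\Gamma_N\{\sigma':\sigma\sigma'\in\mathcal E\}$ and $r=\E\langle W\rangle$. Then, for every $x>0$,
\begin{equation}\label{eq:prekopa}
\E\Big\langle\frac1{1+(x-1)W}\Big\rangle\leq x^{-r}.
\end{equation}
\end{lemma}

\begin{proof}
Let $S(y)$ be the left hand side at $x=e^y$, that is,
\[
S(y)=\sum_\sigma\E\,\frac{e^{\beta H_N(\sigma)}}{\sum_\eta e^{\beta H_N(\sigma\eta)+y\one_{\mathcal E}(\eta)}} .
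\]
The map $(g_{ij},z_i)\mapsto(\sigma_i\sigma_jg_{ij},\sigma_iz_i)$ preserves the law of the disorder, so all terms of the outer sum are equal. Writing $+$ for the constant configuration, we get
\[
S(y)=2^N\,\E\Big(\sum_\eta e^{\beta(H_N(\eta)-H_N(+))+y\one_{\mathcal E}(\eta)}\Big)^{-1}.
\]
Each exponent is linear in $(g,z,y)$. The integrand, multiplied by the Gaussian density, is therefore jointly log-concave. By Pr\'ekopa's theorem \cite{Prek}, $\log S$ is concave on $\mathbb R$. Since $S(0)=1$ and $S'(0)=-r$, we conclude that $S(y)\leq e^{-ry}$.
\end{proof}

\noindent\emph{Remark:} For functions of an overlap that satisfies the Ghirlanda--Guerra identities, equality in \eqref{eq:prekopa} is the one-replica case of Panchenko's invariance principle \cite{Pan}. The inequality needs no such identities and holds in every finite volume.

\begin{proof}[Proof of Proposition \ref{prop:excitations}]
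We apply Lemma \ref{lm:prekopa} with $W(\sigma)=\Gamma_N\{\ell_N(\sigma,\cdot)\geq\delta\}$ and $x=e^{\beta E}$. By Lemma \ref{lm:bonds}, the right hand side of \eqref{eq:prekopa} is at most $e^{-\lambda E}$. Now let $\beta\to\infty$ at fixed $N$. On the event $D_N>E$, we have $xW(\sigma^*)\leq2^Ne^{\beta(E-D_N)}\to0$, so the Gibbs average in \eqref{eq:prekopa} tends to one. Fatou's lemma gives the first bound in \eqref{eq:excitations}.

For the second bound, let $e=\{0,1\}$. Rotation invariance and Lemma \ref{lm:bonds} give
\[
\beta\,\E\big\langle\one\{\sigma_e\neq\sigma_e'\}\one\{\ell_N\geq\delta\}\big\rangle=\beta\,\E\big\langle\ell_N\one\{\ell_N\geq\delta\}\big\rangle\geq\delta\lambda .
\]
We evaluate the left hand side by \eqref{eq:sech}, with $\chi=\sigma_e$ and $\xi=g_e$. Since the density of $g_e$ is at most one, so is the average of $k_T(g_e+\Delta)$ over $g_e$. Hence $\E\,\Gamma^+\otimes\Gamma^-(\ell_N\geq\delta)\geq\delta\lambda$. As $\beta\to\infty$, the conditional measures $\Gamma^\pm$ concentrate on $\sigma^\pm$ (up to a global sign if $h=0$), and the claim follows.
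\end{proof}

\section{Proof of Disorder Chaos}\label{sec:chaos}

\begin{proof}[Proof of Proposition \ref{prop:chaos}]
The bound \eqref{eq:stable} is the case $j=1$, $T=0$ of Lemma \ref{lm:cross}, by \eqref{eq:Qj} and $Q_1=1$.

For \eqref{eq:chaos}, we may assume that $T>0$. Let $\sigma'$ be a sample from $\Gamma_{N,\omega}$, drawn independently of $\tilde g$, and abbreviate $\Gamma^t=\Gamma_{N,\omega^t}$. Define
\[
\mathcal A=\{\sigma:\ell_N(\sigma,\sigma')\leq\delta\},\qquad
\mathcal B=\{\sigma:\ell_N(\sigma,\sigma')\geq2\delta\},\qquad
X=T\log\frac{\Gamma^t(\mathcal A)}{\Gamma^t(\mathcal B)} .
\]
Both sets are nonempty, and we have to bound $\E\,\Gamma^t(\mathcal A)$.

Let $W(\sigma)=\Gamma^t\{\ell_N(\sigma,\cdot)\geq3\delta\}$ and $x=e^{\beta E}$, where $E>0$ will be chosen below. The triangle inequality for $\ell_N$ shows that $W(\sigma)\leq\Gamma^t(\mathcal B)$ for $\sigma\in\mathcal A$. We integrate the elementary bound
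\[
1\leq\frac1{1+(x-1)W}+\min(1,xW)
\]
over $\mathcal A$ with respect to $\Gamma^t$. Since $\omega^t$ has the same law as $\omega$, Lemmas \ref{lm:bonds} and \ref{lm:prekopa} apply to the first term. For the second term, we use $\Gamma^t(\mathcal A)\leq\min(1,e^{\beta X})$ and $\Gamma^t(\mathcal B)\leq e^{-\beta X}$. The result is
\begin{equation}\label{eq:split}
\E\,\Gamma^t(\mathcal A)\leq e^{-\lambda E}+\E f(X),\qquad f(y)=\min(1,e^{\beta y})\min\big(1,e^{\beta(E-y)}\big).
\end{equation}
Note that $\int_{\mathbb R}f=E+2T$.

It remains to bound the density of $X$. Conditionally on $(\omega,\sigma')$, the variable
\[
G=\frac1{\sqrt N}\sum_{i\in\Lambda_N}\tilde g_{i,i+1}\,\sigma_i'\sigma_{i+1}'
\]
is a standard Gaussian, independent of the component of $\tilde g$ in the orthogonal directions. We condition on this component as well. Nearest neighbor couplings have variance one, so the Hamiltonian of $\Gamma^t$ depends on $G$ only through the term
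\[
\sqrt{(2t-t^2)N}\;G\,\big(1-2\ell_N(\sigma,\sigma')\big).
\]
Consequently,
\[
\frac{\partial X}{\partial G}=2\sqrt{(2t-t^2)N}\,\Big(\Gamma^t\big(\ell_N(\cdot,\sigma')\,\big|\,\mathcal B\big)-\Gamma^t\big(\ell_N(\cdot,\sigma')\,\big|\,\mathcal A\big)\Big)\geq2\delta\sqrt\tau .
\]
The conditional density of $X$ is thus at most $1/(\delta\sqrt\tau)$, and \eqref{eq:split} becomes
\[
\E\,\Gamma^t(\mathcal A)\leq e^{-\lambda E}+\frac{E+2T}{\delta\sqrt\tau}.
\]
Choosing $E=(2\lambda)^{-1}\log\tau$ proves \eqref{eq:chaos}.
\end{proof}

\section{The Metastate and the Ground States}\label{sec:meta}

Fix $0\leq T\leq T_0$ and a sequence of sizes along which the law of $(\omega,\Gamma_N)$ converges, with metastate $\kappa$. All limits in $N$ are taken along this sequence. Since the law of $\omega$ does not depend on $N$, an approximation in $L^1$ shows that
\begin{equation}\label{eq:stableconv}
\E\big[\varphi(\omega)F(\Gamma_N)\big]\longrightarrow\E\Big[\varphi(\omega)\int F\,d\kappa_\omega\Big]
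\end{equation}
for every bounded measurable $\varphi$ and every continuous $F$ on $\mathcal P$. By rotation invariance in finite volume, the limiting law of $(\omega,\Gamma)$ is invariant under the translations of $\mathbb Z$.

Let $\E_{\mathrm{ind}}$ be the expectation obtained by sampling $\omega$, then $\Gamma,\Gamma'$ independently from $\kappa_\omega$, and then $(\sigma,\sigma')$ from $\Gamma\otimes\Gamma'$. This law is translation invariant, and so is the one obtained by taking $\Gamma'=\Gamma$. The ergodic theorem shows that $q$ and $\ell$ exist almost surely under both.

We first show that two independent samples from the metastate are at least as decorrelated as the two samples in Proposition \ref{prop:chaos}. The argument rests on the positivity of Gaussian noise correlations, which is familiar from the theory of disorder chaos \cite{Cha}.

\begin{lemma}\label{lm:compare}
Fix $\tau>0$, an integer $m\geq1$ and a finite interval $B\subset\mathbb Z$. Then
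\[
\E_{\mathrm{ind}}\,q_B^{2m}\leq\liminf_{N\to\infty}\E\big\langle q_B^{2m}\big\rangle_{\tau/N}.
\]
\end{lemma}

\begin{proof}
The function $q_B^{2m}$ is an average of finitely many terms $f(\sigma)f(\sigma')$, where $f$ is a product of spins in $B$. It suffices to treat one such term. Put $M(\omega)=\int\Gamma(f)\,\kappa_\omega(d\Gamma)$, so that $\E_{\mathrm{ind}}f(\sigma)f(\sigma')=\E M^2$.

With $t=\tau/N$, we can realize $g=\sqrt{1-t}\,\bar g+\sqrt t\,y$ and $g^t=\sqrt{1-t}\,\bar g+\sqrt t\,y'$, where $\bar g,y,y'$ are independent copies of $g$. The two Gibbs measures are then conditionally independent and identically distributed given $\bar\omega=(\bar g,z)$. For any bounded Lipschitz function $\varphi$ of finitely many coordinates,
\[
\E\big\langle f(\sigma)f(\sigma')\big\rangle_t=\E\Big(\E\big[\Gamma_N(f)\,\big|\,\bar\omega\big]\Big)^2\geq2\,\E\big[\Gamma_N(f)\varphi(\bar\omega)\big]-\E\varphi^2 .
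\]
As $N\to\infty$, we have $t\to0$ and $\varphi(\bar\omega)-\varphi(\omega)\to0$ in $L^2$. By \eqref{eq:stableconv}, the right hand side converges to $2\E[M\varphi]-\E\varphi^2$. Letting $\varphi\to M$ in $L^2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start with \eqref{eq:apart}. Let $B=\{-n,\dots,n\}$, $j=2n+1$ and $\tau\geq2$. We use $|q_B^{2m}-q_N^{2m}|\leq2m|q_B-q_N|$, together with \eqref{eq:lq}, \eqref{eq:chaos} and Lemmas \ref{lm:cross} and \ref{lm:compare}, to obtain
\[
\E_{\mathrm{ind}}\,q_B^{2m}\leq(1-\delta)^{2m}+C\,\frac{\log\tau}{\sqrt\tau}+Cm\,\tau^{1/8}j^{-\theta/4}.
\]
Letting first $n\to\infty$ and then $\tau\to\infty$, we find $\E_{\mathrm{ind}}\,q^{2m}\leq(1-\delta)^{2m}$ for every $m$. Hence $|q|\leq1-\delta$ almost surely.

The event $\{\ell=0\}$ is translation invariant. The ergodic theorem therefore gives, for every $i$,
\[
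\E_{\mathrm{ind}}\big[\one\{\ell=0\}\one\{\sigma_i\sigma_{i+1}\neq\sigma_i'\sigma_{i+1}'\}\big]=\E_{\mathrm{ind}}\big[\one\{\ell=0\}\,\ell\big]=0 .
\]
So $\ell=0$ almost surely implies $\sigma'=\pm\sigma$ and $|q|=1$, which we have just excluded. This proves \eqref{eq:apart}.

We turn to \eqref{eq:together}. At $T=0$, every limit point of $\Gamma_N$ is of the form $\delta_\sigma$ or $\frac12(\delta_\sigma+\delta_{-\sigma})$, and there is nothing to prove. For $T>0$, we apply Lemma \ref{lm:prekopa} to $W(\sigma)=\Gamma_N\{|q_N(\sigma,\cdot)|\leq1-\delta/2\}$, this time with $x<1$. Theorem \ref{thm:FPR} and the choice of $T_0$ give $r\leq2KT/\delta\leq1/2$.

Let $\psi:[0,1]\to[0,1]$ vanish on $[0,1-\delta]$, be equal to one on $[1-\delta/2,1]$, and be linear in between. Then $\langle1-W\rangle\leq\langle\psi(|q_N|)\rangle$, so \eqref{eq:prekopa} and Jensen's inequality give
\[
\E\,\frac x{\langle\psi(|q_N|)\rangle+x}\leq x\,\E\Big\langle\frac1{1-W+xW}\Big\rangle\leq\sqrt x\qquad\text{for }0<x<1 .
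\]
By \eqref{eq:lock}, replacing $q_N$ by $q_B$ changes the left hand side by at most $C_xj^{-\theta/2}$. After this replacement, the integrand is a continuous function of $\Gamma_N$. We let $N\to\infty$ and then $n\to\infty$, and arrive at
\[
\E\int\frac x{\Gamma\otimes\Gamma(\psi(|q|))+x}\,\kappa_\omega(d\Gamma)\leq\sqrt x .
\]
Letting $x\to0$ shows that $\Gamma\otimes\Gamma(\psi(|q|))>0$ almost surely, which implies \eqref{eq:together}.

Finally, if $\Gamma$ were an atom of $\kappa_\omega$, then the pair $(\Gamma,\Gamma)$ would satisfy both \eqref{eq:apart} and \eqref{eq:together}. This is impossible.
\end{proof}

Because the couplings are not summable, it is not automatic that limits of maximizers are ground states. This point is discussed in \cite{Read17}. In our setting it can be checked directly.

\begin{lemma}\label{lm:GS}
Let $T=0$. Sample $\omega$, then $\Gamma$ from $\kappa_\omega$, and then $\sigma$ from $\Gamma$. Almost surely, $\sigma$ is a ground state.
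\end{lemma}

\begin{proof}
In finite volume, put $X_e=\sqrt{v_e}\,g_e\sigma_e^*$. By the gauge symmetry used in Lemma \ref{lm:prekopa}, the vector $(X_e)$ has the law of the couplings conditioned on the event that $+$ maximizes $H_N$. This event is a convex cone in $(g,z)$. The Brascamp--Lieb inequality therefore gives $\Var(\sum_{e\in F}X_e)\leq v(F):=\sum_{e\in F}v_e$ for every set $F$ of pairs.

Gaussian integration by parts gives $\E X_e=\lim_{\beta\to\infty}\beta v_e\,\E(1-\langle\sigma_e\rangle^2)$. If $\sigma_e\neq\sigma_e'$, then $\sigma_i\sigma_i'$ takes its less frequent value at one endpoint of $e$, where a tie is resolved in a fixed way. By rotation invariance, this happens at a given site with probability $\frac12\E\langle1-|q_N|\rangle\leq KT/2$. Hence $\E(1-\langle\sigma_e\rangle^2)\leq2KT$ and $0\leq\E X_e\leq2Kv_e$. If all pairs in $F$ share a common site, then $v(F)\leq2\zeta(\rho)$, and we conclude that
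\begin{equation}\label{eq:tail}
\E\Big(\sum_{e\in F}X_e\Big)^2\leq Cv(F).
\end{equation}

For fixed finite $F$, this bound passes to the limit $N\to\infty$ by Fatou's lemma. The Rademacher--Menshov maximal inequality requires only such bounds for sums over intervals. It shows that the largest partial sum of $\sum_jJ_{ij}\sigma_i\sigma_j$ within the range $2^n\leq|j-i|<2^{n+1}$ has $L^2$ norm at most $C(n+1)2^{n(1-\rho)/2}$. These norms are summable, so the local fields converge almost surely.

Now fix a finite set $A$, and let $E_{A,R}$ be the left hand side of \eqref{eq:GS} with the inner sum restricted to $|j-i|\leq R$. In finite volume, the unrestricted sum is half of the energy lost by reversing $\sigma^*$ on $A$, so it is nonnegative. By \eqref{eq:tail}, the negative part of $E_{A,R}$ has second moment at most $C_AR^{1-\rho}$ for all large $N$. This bound also passes to the limit. Letting $R\to\infty$ gives \eqref{eq:GS}.
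\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
After passing to a deterministic subsequence of $(N_k)$, we may assume that \eqref{eq:stableconv} holds for some metastate $\kappa$. Let $O$ belong to a countable base of the topology of $\mathcal P$, and let $\Omega_O$ be the event that $\Gamma_{N_k,\omega}\notin O$ for all large $k$. We apply \eqref{eq:stableconv} with $\varphi=\one_{\Omega_O}$ and a continuous function $F\geq0$ that is positive exactly on $O$. The left hand side tends to zero, so $\kappa_\omega(O)=0$ almost surely on $\Omega_O$. It follows that, for almost every $\omega$, each point in the support of $\kappa_\omega$ is a limit point of $(\Gamma_{N_k,\omega})_k$.

Fix such an $\omega$ for which Theorem \ref{thm:main} and, if $T=0$, Lemma \ref{lm:GS} hold. Consider the pairs $(\Gamma,\Gamma')$ in the support of $\kappa_\omega$ that satisfy \eqref{eq:apart}. If $T=0$, we require in addition that both measures are carried by ground states. These pairs form a Borel set of full $\kappa_\omega\otimes\kappa_\omega$ measure.

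Mycielski's theorem \cite{Myc} states that, for a non-atomic Borel probability measure on a Polish space, every set of pairs of full product measure contains all pairs of distinct points of some Cantor set. Since $\kappa_\omega$ has no atoms, the corollary follows.
\end{proof}

\end{document}
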